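# A counterexample to the holomorphic periodic orbit conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a compact complex manifold of dimension 10 with a nonsingular holomorphic foliation whose leaves are all elliptic curves and have unbounded area. This disproves the periodic orbit conjecture for holomorphic foliations on compact complex manifolds. The manifold is an intermediate quotient, in the sense of Cupit-Foutou and Zaffran, for a non-reductive group, and it carries a balanced metric. We also construct a simply connected counterexample.

## 1. Introduction

All foliations in this paper are nonsingular. A compact leaf is *stable* if it has a basis of neighbourhoods that are unions of leaves. Let $\mathcal F$ be a foliation of a compact manifold with all leaves compact. By Epstein [E2], the following are equivalent:

- every leaf is stable;
- every leaf has finite holonomy;
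- the volumes of the leaves are bounded;
- the leaf space is Hausdorff.

The *periodic orbit conjecture*, which goes back to Reeb, asserts that these conditions always hold.

### Previous results

In the real category the conjecture is true in codimension 1 (Reeb) and in codimension 2 [E1, EMS, V]. It is false in higher codimension, by examples of Sullivan and Thurston [S] and of Epstein and Vogt [EV].

For holomorphic foliations on compact complex manifolds, the conjecture is known in the following cases:

- on Kähler manifolds (Edwards, Millett and Sullivan [EMS]; see also Pereira [P]);
- in complex codimension one (Kaup [Kp]);
- for the orbits of a global holomorphic vector field (Holmann [H1, H2]);
- for foliations by curves with a plurinegative taming form (Ivashkovich [I]).

Müller [Mü] found an unstable holomorphic foliation with compact leaves, but on a *non-compact* manifold. Recently Ribón [R1] proved that each leaf lies in an invariant analytic germ of larger dimension on which the foliation is stable. In codimension two he obtained a compact invariant analytic set, of codimension at most one, with this property [R2]. Both papers, the second from December 2026, record the general holomorphic case as open.

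### New results

Put $\zeta=e^{2\pi i/3}$ and $R=\mathbb Z[\zeta]$.

**Theorem A.** *There are a connected compact complex manifold $X$ of dimension $10$, a holomorphic foliation $\mathcal F$ of $X$ by curves, and a surjective holomorphic map $t:X\to\mathbb P^1$, constant on the leaves, with the following properties.*

1. *Every leaf is compact and biholomorphic to $\mathbb C/R$.*
2. *For every Hermitian metric there is $C>0$ such that each leaf with $0<|t|\le1$ has area between $C^{-1}|t|^{-4}$ and $C|t|^{-4}$.*
3. *Every leaf in $\{t=0\}$ is unstable and has infinite holonomy. All other leaves have trivial holonomy.*
4. *$X$ admits a balanced metric.*

Thus the holomorphic periodic orbit conjecture is false, and "Kähler" cannot be weakened to "balanced" in the theorem of Edwards, Millett and Sullivan. Products with projective spaces give counterexamples with leaves of any dimension $\ge1$ and any codimension $\ge9$. We do not settle codimensions $2$ to $8$.

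**Theorem B.** *There is a simply connected compact complex manifold, of dimension $57$, with a holomorphic foliation whose leaves are all elliptic curves and have unbounded area.*

### The method

Cupit-Foutou and Zaffran [CZ] start from a complete quotient $U/H$ by an algebraic torus $H$. They divide $U$ instead by a closed, cocompact, non-algebraic subgroup of $H$. This *intermediate quotient* is a compact, usually non-Kähler manifold lying over $U/H$.

We apply this idea to a principal bundle $\mathcal P\to S$ over a projective surface. Its structure group $G$ is the semidirect product of a Heisenberg group with $SL_2(\mathbb C)$. We take $X=\mathcal P/\Gamma$, where $\Gamma\subset G$ is a cocompact lattice.

The role of the Heisenberg group is borrowed from Thurston's real example [S]. When a closed plane curve is dilated by $1/t$, its area grows like $1/t^2$, so the central direction can dominate in the limit. The holomorphic difficulty is that a compact curve has no nonconstant holomorphic map to $\mathbb C^2$. We use a meromorphic map whose branches at infinity have high contact with their asymptotes (§2). Its poles can then be absorbed, after a blow-up, by one-dimensional tori of $SL_2(\mathbb C)$ (§3).

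## 2. An elliptic curve in the plane

Let $\omega=\det$ be the standard symplectic form on $\mathbb C^2$.

**Lemma 1.** *There are an elliptic curve $E\cong\mathbb C/R$, a nonzero holomorphic vector field $\tau$ on $E$, a finite set $\Sigma\subset E$, and holomorphic maps $v:E\setminus\Sigma\to\mathbb C^2$ and $c:E\setminus\Sigma\to\mathbb C$ with the following properties. A prime denotes the derivative along $\tau$.*

(a) *$\omega(v,v')-c'=1$.*

(b) *Let $a\in\Sigma$, and let $z$ be the local coordinate with $z(a)=0$ and $z'=1$. There is a basis $e_a,f_a$ of $\mathbb C^2$ with $\omega(e_a,f_a)=1$ such that $v=pe_a+qf_a$, where $zp$, $q$ and $q'/z^2$ are holomorphic at $a$.*

(c) *At least three of the lines $\mathbb Ce_a$ are distinct.*

*Proof.* Fix a root $r$ of
$$9r^2+22r+15=0. \tag{1}$$
Note that $r$ is not real. The cubic
$$\Phi(x)=x^3+3x^2-3rx-\tfrac53r$$
has discriminant $12r(9r^2+23r+15)=12r^2\neq0$. So $y^3=\Phi(x)$ defines a smooth projective cubic $E$. The automorphism $y\mapsto\zeta y$ has order three and has fixed points, hence $E\cong\mathbb C/R$.

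Let $\tau$ be dual to the nowhere vanishing holomorphic form $dx/y^2$. Then $x'=y^2$ and $y'=x^2+2x-r$. The function $x$ has three simple zeros and three simple poles. Let $\Sigma$ consist of these six points. Put
$$P=x-\frac{1+2r}{x},\qquad Q=y\Big(1-\frac rx\Big),\qquad A=x^2+2x,\qquad B=\frac{2r}{x}+\frac{5r}{3x^2},$$
and define the constants
$$m=3+\tfrac{13}{3}r,\qquad \gamma=m+r(r-1)=\tfrac49(2r+3)\neq0 .$$
Direct differentiation gives
$$y'=A-r,\qquad (y/x)'=B-1,\qquad Q'=A-rB. \tag{2}$$
Multiplying out, we find
$$
\begin{aligned}
PQ'-QP'&=\Big(x-\frac{1+2r}{x}\Big)(A-rB)-\Phi(x)\Big(1-\frac rx\Big)\Big(1+\frac{1+2r}{x^2}\Big)\\
&=(r-1)A-\frac{9r^2+22r+15}{3}+\frac{2rm}{x}+\frac{r(5+7r-6r^2)}{3x^2}.
\end{aligned}
$$
By (1), the constant term vanishes and $5+7r-6r^2=5m$. Therefore
$$PQ'-QP'=(r-1)A+mB. \tag{3}$$
Choose a square root of $\gamma$ and set
$$v=\gamma^{-1/2}(P,Q),\qquad c=\gamma^{-1}\big((r-1)y+my/x\big).$$
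Then (a) follows from (2) and (3).

The same equations give
$$(P-r+1)Q'-QP'=\gamma B,\qquad (P+m/r)Q'-QP'=\gamma A/r .$$
The function $B$ vanishes at the poles of $x$, and $A$ vanishes at the zeros of $x$. So at each $a\in\Sigma$ there is a function $\tilde P=P+\text{const}$ with $\tilde PQ'-Q\tilde P'=O(z)$.

Since $\tilde P$ has a simple pole at $a$, we get $(Q/\tilde P)'=O(z^3)$. Hence $Q/\tilde P=\lambda_a+O(z^4)$ for some $\lambda_a\in\mathbb C$, and
$$Q-\lambda_aP=\text{const}+O(z^3).$$
This proves (b), with $e_a=(1,\lambda_a)$ and $f_a=(0,1)$. At the three poles of $x$ we have $\lambda_a=1,\zeta,\zeta^2$, which proves (c). ∎

## 3. The foliation

For a complex symplectic vector space $(V,\Omega)$, let $\mathrm{Heis}(V)=V\times\mathbb C$ with the product
$$(v_1,c_1)(v_2,c_2)=(v_1+v_2,\;c_1+c_2+\Omega(v_1,v_2)).$$
A symplectic linear map $\ell$ acts on this group by $(v,c)\mapsto(\ell v,c)$. Put
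$$J=\mathrm{Heis}(\mathbb C^2)\rtimes SL_2(\mathbb C).$$
The subgroup $Z=\{0\}\times\mathbb C$ is central in $J$. Let $\mathsf Z$ be its infinitesimal generator, so that $\operatorname{Lie}J=\mathbb C^2\oplus\mathbb C\mathsf Z\oplus\mathfrak{sl}_2$. For a map $g=(v,c)$ into $\mathrm{Heis}(\mathbb C^2)$ we have
$$g^{-1}dg=dv+\big(dc-\omega(v,dv)\big)\mathsf Z. \tag{4}$$

Call a connected compact complex manifold $F$ with a holomorphic left $J$-action *admissible* if the stabilizer in $Z\cong\mathbb C$ of every point is a lattice of rank two. The $Z$-orbits are then elliptic curves. For $\alpha\in\operatorname{Lie}J$, let $\alpha_F$ denote the vector field $\varphi\mapsto\frac{d}{ds}\big|_{s=0}\exp(s\alpha)\varphi$ on $F$.

Let $S$ be the blow-up of $E\times\mathbb P^1$ at the points of $\Sigma\times\{0\}$. Let $t:S\to\mathbb P^1$ be the projection, and put $S_0=t^{-1}(0)$.

**Proposition 2.** *Let $F$ be admissible. There are a holomorphic fibre bundle $X\to S$, with fibre $F$ and structure group $J$, and a holomorphic foliation $\mathcal F$ of $X$ by curves, such that:*

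(i) *over $S\setminus S_0$ we have $X=E\times(\mathbb P^1\setminus\{0\})\times F$, and the leaves are the curves $E\times\{t\}\times\{\varphi\}$;*

(ii) *over $S_0$ the leaves are the $Z$-orbits in the fibres;*

(iii) *assertions 2 and 3 of Theorem A hold.*

*Proof.* **Step 1: the bundle.** Choose disjoint small coordinate discs $\Delta_a$ around the points of $\Sigma$, on which Lemma 1(b) holds. We cover $S$ by
$$U_\infty=S\setminus S_0,\qquad U_0=(E\setminus\Sigma)\times\mathbb C,$$
and, for each $a$, the two standard charts of the blow-up of $\Delta_a\times\mathbb C$. Dropping the index $a$, these are:

- $U_1$, with coordinates $(z,u)$ and $t=zu$;
- $U_2$, with coordinates $(w,t)$ and $z=wt$.

Define $\delta:\mathbb C^*\to SL_2(\mathbb C)$ by $\delta(\lambda)e=\lambda^{-1}e$ and $\delta(\lambda)f=\lambda f$. Let $\mathsf H\in\mathfrak{sl}_2$ be its derivative at $1$.

Put $b=c+pq$. Lemma 1(a) says that $c'=pq'-qp'-1$, so
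$$b'=2pq'-1. \tag{5}$$
The right side is holomorphic at $a$ by Lemma 1(b). Hence $b$ is holomorphic on $\Delta_a$.

Define holomorphic maps $g_i:U_i\setminus S_0\to J$ by
$$g_\infty=1,\qquad g_0=\Big(\frac vt,\frac c{t^2}\Big),\qquad g_1=g_0\,\delta(z^2),\qquad g_2=\Big(\frac{qf}t,\frac b{t^2}\Big)\delta(t^2).$$
We claim that each $g_{ij}=g_i^{-1}g_j$ extends to a holomorphic map $U_i\cap U_j\to J$. The only overlaps of distinct charts that meet $S_0$ are $U_0\cap U_1$ and $U_1\cap U_2$.

On $U_0\cap U_1$ we have $z\ne0$, and $g_{01}=\delta(z^2)$ is holomorphic.

On $U_1\cap U_2$ we have $w\neq0$. Since $\omega(f,e)=-1$, we can write $g_0=(qf/t,\,b/t^2)\,(pe/t,\,0)$. Therefore
$$g_{21}=\delta(t^{-2})\Big(\frac{pe}t,0\Big)\delta(z^2)=\Big(\frac{zp}{w}\,e,\,0\Big)\delta(w^2),$$
which is holomorphic. This proves the claim.

The cocycle identities hold by continuity. Let $X\to S$ be the associated bundle with fibre $F$. It is a connected compact complex manifold. Its fibre coordinates $\varphi_i\in F$ satisfy $\varphi_i=g_{ij}\varphi_j$. In particular, $\varphi_i=g_i^{-1}\varphi_\infty$ where $t\neq0$.

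**Step 2: a vector field.** The vector field $\eta=t^2\tau$ on $E\times\mathbb C^*$ extends holomorphically across $S_0$ and vanishes there. This is clear on $U_0$, and in the other charts
$$\eta=t\,(t\partial_z-u^2\partial_u)\ \text{ on }U_1,\qquad \eta=t\,\partial_w\ \text{ on }U_2 .$$
Over $E\times\mathbb C^*$, let $\xi$ be the lift of $\eta$ to $X$ that keeps $\varphi_\infty$ constant. Differentiating $\varphi_i=g_i^{-1}\varphi_\infty$ shows that, in the chart $U_i\times F$,
$$\xi=\eta+(\alpha_i)_F,\qquad\text{where }\ \alpha_i=-g_i^{-1}dg_i(\eta).$$
Using (4), Lemma 1(a), (5) and $\eta(t)=0$, we compute
$$
\begin{aligned}
\alpha_0&=\mathsf Z-t\,v',\\[2pt]
\alpha_1&=\operatorname{Ad}(\delta(z^{-2}))\,\alpha_0-\frac{2t^2}{z}\mathsf H
=\mathsf Z-t\Big(z^2p'\,e+\frac{q'}{z^2}\,f+2u\,\mathsf H\Big),\\[2pt]
\alpha_2&=-\frac{q'}t\,f-b'\,\mathsf Z
=\mathsf Z-t\,\frac{q'}{z^2}\Big(w^2f+2w\,(zp)\,\mathsf Z\Big).
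\end{aligned}
$$
By Lemma 1(b), the functions $zp$, $z^2p'$ and $q'/z^2$ are holomorphic on $\Delta_a$. So in all three cases $\alpha_i-\mathsf Z$ is $t$ times a holomorphic map $U_i\to\operatorname{Lie}J$.

Consequently $\xi$ extends holomorphically to $\{t\neq\infty\}\subset X$, and
$$\xi=\mathsf Z_F\quad\text{at every point of }\{t=0\}. \tag{6}$$

The field $\xi$ has no zeros. Where $t\neq0$ this holds because $\eta\ne0$. Where $t=0$ it follows from (6) and admissibility. So $\xi$ defines a holomorphic foliation of $\{t\ne\infty\}$. On $\{t\neq0,\infty\}$ it agrees with the product foliation in (i), and the two glue to a foliation $\mathcal F$ of $X$. Assertion (ii) follows from (6).

**Step 3: area and holonomy.** Fix a Hermitian metric on $X$. On the compact set $\{|t|\le1\}$, the norm $|\xi|$ is bounded above and below by positive constants. Let $d\mu$ be the flat area form on $E$ for which $\tau$ has length one. For $0<|t|\le 1$, the leaf $E\times\{t\}\times\{\varphi\}$ has area
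$$\int_E|t^{-2}\xi|^2\,d\mu .$$
This gives assertion 2 of Theorem A.

Leaves with $t\neq0$ have trivial holonomy, by (i). Now consider the composite $X\to S\to E$. A leaf in $\{t=0\}$ maps to a point of $E$, while every other leaf maps onto $E$. So the preimage of a small disc around that point contains no leaf with $t\ne0$. Since $\{t=0\}$ has empty interior, the given leaf is unstable. By Reeb's local stability theorem, a compact leaf with finite holonomy is stable. Hence the holonomy of the given leaf is infinite. ∎

The field $\xi$ has a pole along $\{t=\infty\}$, so there is no conflict with Holmann's theorem.

## 4. An admissible fibre

Let $K=\mathbb Q(\zeta)$. We use the following classical theorem of Hey. It is a special case of the compactness criterion of Borel–Harish-Chandra [BH] and Mostow–Tamagawa [MT].

> Let $D$ be a central division algebra of degree $n$ over $K$, and let $\Lambda\subset D$ be an $R$-order. Identify $D\otimes_K\mathbb C$ with $M_n(\mathbb C)$, so that $\Lambda$ is a full lattice in $M_n(\mathbb C)$. Then $\Lambda^1=\Lambda\cap SL_n(\mathbb C)$ is a discrete cocompact subgroup of $SL_n(\mathbb C)$.

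Put
$$\mathbf i=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad \mathbf j=\begin{pmatrix}\sqrt7&0\\0&-\sqrt7\end{pmatrix},\qquad \Lambda=R+R\,\mathbf i+R\,\mathbf j+R\,\mathbf{ij}.$$
Then $\Lambda$ is an order in the quaternion algebra $(-1,7)_K$. This is a division algebra, because $K$ embeds in $\mathbb Q_7$ and $-1$ is not a square modulo $7$.

Let $V=M_2(\mathbb C)$, with $SL_2(\mathbb C)$ acting by left multiplication. For matrices $L=(L_1|L_2)$ and $M=(M_1|M_2)$, written by columns, define the invariant symplectic form
$$\Omega(L,M)=\omega(L_1,M_1)+\omega(L_2,M_2)=\operatorname{tr}\big(\operatorname{adj}(L)\,M\,\mathbf i\big).$$
The ring $\Lambda$ is stable under taking adjugates, and its elements have traces in $R$. Hence $\Omega(\Lambda,\Lambda)\subset R$. It follows that
$$\Gamma=(\Lambda\times R)\rtimes\Lambda^1\quad\text{is a discrete subgroup of}\quad G=\mathrm{Heis}(V)\rtimes SL_2(\mathbb C).$$
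It is cocompact, since $\Lambda\times R$ is cocompact in $\mathrm{Heis}(V)$ and $\Lambda^1$ is cocompact in $SL_2(\mathbb C)$.

The map $v\mapsto(v|0)$ is symplectic and equivariant, so it embeds $J$ in $G$. Thus $J$ acts on $F=G/\Gamma$, a connected compact complex manifold of dimension $8$. The subgroup $Z$ is central in $G$, and $Z\cap\Gamma=R$. Hence every point of $F$ has stabilizer exactly $R$ in $Z$. So $F$ is admissible, and all its $Z$-orbits are isomorphic to $\mathbb C/R$.

Proposition 2 now proves assertions 1–3 of Theorem A. If $\mathcal P\to S$ is the principal $G$-bundle with cocycle $g_{ij}$, then our manifold is the intermediate quotient
$$\mathcal P\longrightarrow X=\mathcal P/\Gamma\longrightarrow S=\mathcal P/G .$$

## 5. The balanced metric

A Hermitian metric on an $n$-fold is *balanced* if the $(n-1)$st power of its fundamental form is closed. Every strictly positive $(n-1,n-1)$-form is the $(n-1)$st power of a positive $(1,1)$-form [Mi]. So it suffices to find a closed strictly positive $(9,9)$-form on $X$. Write $\mathfrak g=\operatorname{Lie}G=V\oplus\mathbb C\mathsf Z\oplus\mathfrak{sl}_2$.

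**Lemma 3.** $H^0(S,(\operatorname{ad}\mathcal P)^*)=0$.

*Proof.* Over $U_\infty$, a section is a holomorphic map $\sigma$ to $\mathfrak g^*$. Since $E$ is compact, $\sigma$ depends only on $t\in\mathbb P^1\setminus\{0\}$. Moreover $\sigma\circ\operatorname{Ad}(g_i)$ extends holomorphically to $U_i$ for every $i$.

First, $\sigma(\mathsf Z)$ is holomorphic on $\mathbb P^1$, hence constant. For $M\in V$, the function
$$\sigma(\operatorname{Ad}(g_0)M)=\sigma(M)+2t^{-1}\,\Omega\big((v|0),M\big)\,\sigma(\mathsf Z)$$
is holomorphic on $U_0$. Comparing two points of $E$ at which $v$ takes different values gives $\sigma(\mathsf Z)=0$. The same formula then shows that $\sigma|_V$ is constant.

If both columns of $M$ lie in $\mathbb Ce_a$, then $\sigma(\operatorname{Ad}(g_2)M)=t^{-2}\sigma(M)$, so $\sigma(M)=0$. By Lemma 1(c), such matrices span $V$ as $a$ varies. Thus $\sigma|_V=0$.

Now $\sigma\circ\operatorname{Ad}(g_0)=\sigma$, so $\sigma$ is constant. Let $\mathsf N_a\in\mathfrak{sl}_2$ be nilpotent with image $\mathbb Ce_a$. Then $\sigma(\operatorname{Ad}(g_2)\mathsf N_a)=t^{-4}\sigma(\mathsf N_a)$, so $\sigma(\mathsf N_a)=0$. By Lemma 1(c), the $\mathsf N_a$ span $\mathfrak{sl}_2$. Hence $\sigma=0$. ∎

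*Proof of assertion 4 of Theorem A.* Let $\beta$ be a Kähler form on $S$. Choose a smooth connection form $\theta$ of type $(1,0)$ on $\mathcal P$. Its curvature $\Theta$ has components of types $(2,0)$ and $(1,1)$.

Adding an $\operatorname{ad}\mathcal P$-valued $(1,0)$-form $\rho$ to $\theta$ changes $\Theta\wedge\beta$ by $\bar\partial(\rho\wedge\beta)$. Every $\operatorname{ad}\mathcal P$-valued $(2,1)$-form can be written as $\rho\wedge\beta$. By Lemma 3 and Serre duality, $H^{2,2}(S,\operatorname{ad}\mathcal P)=0$. We may therefore assume that $\Theta\wedge\beta=0$.

Let $\theta^1,\dots,\theta^8$ be the components of $\theta$ in a basis of $\mathfrak g$, and put $\nu=\theta^1\wedge\dots\wedge\theta^8$. Since $\mathfrak g$ is perfect, $\det\operatorname{Ad}=1$, so $\nu$ is $G$-invariant. Substitute $d\theta=\Theta-\frac12[\theta,\theta]$ in $d\nu$. The bracket terms contain nine of the forms $\theta^k$ and so vanish. Hence $d\nu\wedge\beta=0$, and $\nu\wedge\bar\nu\wedge\beta$ is closed.

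A Hermitian metric $h$ on $\operatorname{ad}\mathcal P$ gives a $G$-invariant form $\chi=i\sum h_{kl}\,\theta^k\wedge\bar\theta^l$ on $\mathcal P$. On each fibre, identified with $G$, it restricts to a right-invariant Hermitian form. Since $G$ is unimodular, its right-invariant holomorphic $7$-forms are closed. Thus $\chi^7$ is closed on each fibre. Since $\beta^2$ has top degree on $S$, the form $\chi^7\wedge\beta^2$ is closed on $\mathcal P$.

The closed $G$-invariant form
$$\chi^7\wedge\beta^2+\nu\wedge\bar\nu\wedge\beta$$
is strictly positive, as one sees in a coframe that diagonalizes $\chi$ and $\beta$. It descends to $X=\mathcal P/\Gamma$. ∎

## 6. Proof of Theorem B

We make first the fibre and then the base simply connected. The use of a Hilbert square in the first step is in the spirit of Guan's constructions [G].

### The fibre

Let $\Lambda$ now be an $R$-order in a central division algebra of degree $3$ over $K$. Let $SL_3(\mathbb C)$ act on $V=M_3(\mathbb C)^2$ by $\ell(L,M)=(\ell L,M\ell^{-1})$. This action preserves the symplectic form
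$$\Omega\big((L,M),(\tilde L,\tilde M)\big)=\operatorname{tr}(\tilde ML-M\tilde L),$$
which takes values in $R$ on $\Lambda\oplus\Lambda$. As in §4,
$$\Gamma_3=\big((\Lambda\oplus\Lambda)\times R\big)\rtimes\Lambda^1$$
is a cocompact lattice in the simply connected group $G_3=\mathrm{Heis}(V)\rtimes SL_3(\mathbb C)$, which has dimension $27$.

Embed $SL_2$ in $SL_3$ as the upper left block. Send $v\in\mathbb C^2$ to $(L_v,M_v)$, where $L_v$ has first column $(v,0)$, $M_v$ has first row $(\frac12\omega(\cdot,v),0)$, and all other entries vanish. This map is symplectic and equivariant, so it embeds $J$ in $G_3$. Thus $F_1=G_3/\Gamma_3$ is admissible, with all $Z$-stabilizers equal to $R$.

We claim that the finitely generated group $\Gamma_3=\pi_1(F_1)$ has finite abelianization. Let $\psi:\Gamma_3\to\mathbb R$ be a homomorphism.

- It vanishes on $R$, because the commutators in $(\Lambda\oplus\Lambda)\times R$ generate a nonzero ideal of $R$.
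- It vanishes on $\Lambda\oplus\Lambda$, because it is invariant under the scalar matrix $\zeta\in\Lambda^1$, and $1+\zeta+\zeta^2=0$.
- It vanishes on $\Lambda^1$, because lattices in $SL_3(\mathbb C)$ have finite abelianization by Kazhdan's theorem [Kz].

This proves the claim.

Let $W$ be the blow-up of $F_1\times F_1$ along the diagonal, and let $F_2$ be its quotient by the exchange of factors. The involution fixes exactly the exceptional divisor, so $F_2$ is a compact complex manifold. The diagonal action of $J$ induces an action on $F_2$.

An element of $Z$ that fixes a point of $F_2$ permutes a set of at most two points of $F_1$. So every $Z$-stabilizer lies between $R$ and $\frac12R$, and $F_2$ is admissible.

Take a base point in $W$ fixed by the involution. Loops at its image lift to loops, so the map $\Gamma_3\times\Gamma_3=\pi_1(W)\to\pi_1(F_2)$ is surjective. This map is invariant under the exchange of factors. The two commuting factors therefore have the same image. Hence $\pi_1(F_2)$ is an abelian quotient of $\Gamma_3$, and so it is finite.

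The universal cover $F$ of $F_2$ is thus compact, of dimension $54$. The action lifts to $F$ because $J$ is simply connected. The $Z$-stabilizers on $F$ have finite index in those on $F_2$, so $F$ is admissible. Let $X\to S$ now denote the foliated bundle given by Proposition 2 for this $F$.

### The base

Here we use an intermediate quotient by a subgroup of a torus, as in [CZ]. Let $T$ be the blow-up of $\mathbb P^1\times\mathbb P^1$ at $(\infty,0)$, and let $t$ be the first coordinate. Write $\{t=\infty\}=D_1\cup D_2$, with $D_2$ exceptional. Let $U\to T$ be the principal $(\mathbb C^*)^2$-bundle associated with $\mathcal O(D_1)\oplus\mathcal O(D_2)$.

The strict transforms of $\mathbb P^1\times\{1\}$ and $\mathbb P^1\times\{0\}$ have intersection numbers $(1,0)$ and $(0,1)$ with $(D_1,D_2)$. So $\pi_2(T)\to\pi_1((\mathbb C^*)^2)$ is onto, and $U$ is simply connected.

The homomorphism
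$$(\mathbb C^*)^2\cong(\mathbb C/\mathbb Z)^2\longrightarrow\mathbb C/R\cong E,\qquad (s_1,s_2)\mapsto s_1+\zeta s_2,$$
is surjective, with kernel isomorphic to $\mathbb C$. The intermediate quotient $N=U/\mathbb C$ is therefore a simply connected compact complex threefold. It is a principal $E$-bundle over $T$, and over $\{t\neq\infty\}$ it is the product $E\times\mathbb C\times\mathbb P^1$.

Glue
$$X|_{t\neq\infty}\times\mathbb P^1\qquad\text{and}\qquad N|_{t\ne0}\times F$$
along their common open subset $E\times\mathbb C^*\times\mathbb P^1\times F$. The result $Y$ is a holomorphic bundle with fibre $F$ over the blow-up of $N$ along $\Sigma\times\{0\}\times\mathbb P^1$. Base and fibre are compact and simply connected, so the same holds for $Y$. Its dimension is $3+54=57$.

Foliate the first piece by the leaves of $\mathcal F$ times points of $\mathbb P^1$. Foliate the second by the fibres of $N\to T$ times points of $F$. The two foliations agree on the overlap, and all leaves are elliptic curves. By Proposition 2(iii), the areas of the leaves with $t\neq0$ tend to infinity as $t\to0$. ∎
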